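\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{The circular chromatic number of the plane is at least 6}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the unit-distance graph of the plane has no circular $r$-colouring for any real $r<6$. The best lower bound known for the Hadwiger-Nelson problem, that five colours do not suffice, is the case $r=5$. The case $r=6$ is equivalent to what remains of that problem, and we do not settle it.
\end{abstract}

\maketitle

\section{Introduction}
How short can a circle be if its points are to serve as colours for the plane, with points at distance 1 receiving colours at least 1 apart along the circle? Such an assignment, with values in $\R/r\Z$, is a \emph{circular $r$-colouring}, and the infimum of the possible $r$ is the circular chromatic number $\chi_c$ of the plane. This parameter, introduced for finite graphs by Vince [Vin], refines the chromatic number $\chi$: for an integer $r$, a circular $r$-colouring exists exactly when an ordinary one does, and $\chi=\lceil\chi_c\rceil$. The bounds $4\le\chi\le7$ date from 1950 (see [Soi]). De Grey [dG] raised the lower bound to 5 in 2018, and OpenAI [OAI] raised it to 6 in September 2026. For the circular problem, DeVos et al.\ [DEG] proved $\chi_c\ge4$ and Junosza-Szaniawski [JS] proved $\chi_c\le4+4/\sqrt3<6.31$. The theorem of [OAI] says that $\chi_c>5$, with no specified margin. We prove the following.

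\begin{theorem}\label{main}
The plane has no circular $r$-colouring with $r<6$. Hence $6\le\chi_c<6.31$, and for every $r<6$ some finite unit-distance graph in the plane has circular chromatic number greater than $r$.
\end{theorem}

The statement about finite graphs follows from the first by compactness. Since $\chi=7$ if and only if $\chi_c>6$, no larger lower bound is possible without solving the Hadwiger-Nelson problem. One step of the proof applies to any number of colours.

\begin{theorem}\label{open}
Let $H$ be a finite graph. The unit-distance graph of the plane has a homomorphism to $H$ if and only if the unit-distance graph of some dense open subset of the plane has a locally constant homomorphism to $H$.
\end{theorem}

The argument runs as follows.
\begin{enumerate}
\item We prove Theorem \ref{open}, which lets us work with open colour classes.
\item We show that a region whose colouring has no large jumps, and in particular a 3-coloured region, contains no \emph{tripod}, a figure in which a unit rod can be turned round. So a colouring of the plane must jump by at least 2 along some connected set, which we call a \emph{fault}.
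\item When $r<6$, the unit circles centred on a fault sweep out a 3-coloured annulus, and this annulus is crossed by further faults. We show that three of those yield a 3-coloured tripod, unless the original fault is an arc of a unit circle whose annulus is coloured in one particular way.
\item If every fault is of that kind, we build a 3-coloured tripod from two faults.
\end{enumerate}

Step 1 starts from the transfer to measurable colourings in [OAI], and uses density points in the manner of Falconer [Fal]. We do not use the geometric half of [OAI], nor any computation. The exclusion of colours from the region swept out by a connected set is taken from Sokolov and Voronov [SV] and from [OAI]. Winding numbers of 3-coloured circles, and the idea of playing off two such circles whose centres are between 1 and 2 apart, come from Voronov's work [Vor] on forbidden intervals of distances. Steps 3 and 4 must in addition handle boundaries that are arcs of unit circles, which the seven-colour theorems of [SV] and [Vor] avoid.

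We identify the plane with $\mathbb C$. Points at distance 1 are \emph{neighbours}, and $\Gamma(x)$ is the unit circle with centre $x$.

\section{Colourings by open sets}
A finite set can be translated into any dense open set, so the ``if'' part of Theorem \ref{open} follows by compactness. Suppose conversely that the plane has a homomorphism to $H$. We call the vertices of $H$ colours, and say that two colours \emph{conflict} if they are equal or non-adjacent.

\subsection{From arbitrary colourings to measurable ones}
The transfer theorem of [OAI] is stated for complete graphs $H$. Its proof extends to all $H$ by polarisation, as we now check.

Let $E$ be the field of algebraic numbers and $U$ the group of its elements of modulus 1. Let $D$ be the compact dual of the discrete additive group $E$, and $D_0\subset D$ the Borel set of characters that are continuous in the Euclidean topology. We quote two results; see also [KKV, Section 4].
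\begin{enumerate}
\item[(a)] [OAI, Theorem 2.3] The only $U$-invariant Borel probability measure on $D$ that vanishes on $D_0$ is Haar measure.
\item[(b)] [OAI, Lemma 4.1] Let $E$ act on a compact metric space, preserving a Borel probability measure $\mu$, and let $T_z$ be the induced operators on $L^2(\mu)$. The spectral projection $P$ belonging to $D_0$ is a conditional expectation, and its range consists of the $v$ with $\|T_zv-v\|_2\to0$ as $z\to0$.
\end{enumerate}

The homomorphisms from $E$ to $H$ form a nonempty compact metric space. The solvable group $E\rtimes U$ acts on it and so preserves a probability measure $\mu$. Let $e_t$ be the indicator of the event that the origin has colour $t$. Then $\langle e_t,T_ue_{t'}\rangle=0$ whenever $u\in U$ and $t,t'$ conflict. Write $e_t=p_t+w_t$, where $p_t=Pe_t$. The projection $P$ commutes with translations and rotations. Thus any linear combination $w$ of the $w_t$ is fixed by $U$, and its spectral measure is $U$-invariant and vanishes on $D_0$. By (a), $\langle w,T_uw\rangle=0$ for $u\in U$, and polarisation gives $\langle w_t,T_uw_{t'}\rangle=0$. The mixed terms also vanish, so $\langle p_t,T_up_{t'}\rangle=0$ for conflicting $t,t'$.

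By (b), the $p_t$ are nonnegative with sum 1, and $z\mapsto T_zp_t$ extends continuously to $\mathbb C$. Take jointly measurable versions $p_t(z,\omega)$. Since $U$ is dense in the unit circle, Fubini's theorem gives an $\omega$ such that $\sum_tp_t(z,\omega)=1$ for almost every $z$, and $p_t(z,\omega)p_{t'}(z+u,\omega)=0$ for almost every $z$ and unit vector $u$ whenever $t,t'$ conflict. Give $z$ the first colour $t$ with $p_t(z,\omega)>0$. In this measurable colouring almost no pair of neighbours conflicts.

\subsection{From measurable colourings to open ones}
Let $A_t$ be the set of density points of colour $t$. If $y$ has a neighbour $z\in A_{t'}$ and $t$ conflicts with $t'$, then
\begin{equation}\label{fal}
A_t\text{ has density }0\text{ at }y.
\end{equation}
Otherwise, for some small $\delta$ and every unit vector $u$ within $\delta$ of $z-y$, a positive proportion of the points $y'$ within $\delta$ of $y$ would have $y'\in A_t$ and $y'+u\in A_{t'}$.

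Let $O_t$ be the interior of the closure of $A_t$. Let $B_t$ be the open set of points having a neighbour in $O_{t'}$ for some $t'$ that conflicts with $t$, and put $W_t=O_t\setminus\overline{B_t}$. If $t,t'$ conflict, no point of $W_t$ has a neighbour in $W_{t'}$. It suffices to show that the $W_t$ have dense union, for we can then make them disjoint by deleting from each the closures of the earlier ones.

Suppose that an open disc $Q$ misses every $W_t$. If $A_t$ is not dense in $Q$, shrink $Q$ so that it misses $A_t$. If $A_t$ is dense in $Q$, then $Q\subset\overline{B_t}$, and we shrink $Q$ so that it lies in $B_t$. Do this for each $t$ in turn, and let $t_1,\dots,t_m$ be the colours of the second kind. We claim that for each $l\le m$ some $y\in Q$ has neighbours $z_1,\dots,z_l$, where $z_i\in A_{t_i'}$ for a colour $t_i'$ that conflicts with $t_i$. For $l=m$ this is absurd, since by \eqref{fal} every $A_t$ then has density 0 at $y$.

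The claim is trivial for $l=0$. Suppose that $y$ satisfies it for some $l<m$. As $y\in B_{t_{l+1}}$, an arc of $\Gamma(y)$ lies in $O_{t'}$ for some $t'$ that conflicts with $t_{l+1}$. Choose $w$ on this arc with $w-y$ parallel to none of the $z_i-y$. For small $\delta$, choose $z\in A_{t'}$ within $\delta^2$ of $w$, and let $\gamma$ be the arc of $\Gamma(z)$ within $\delta$ of $y$. Fix $i\le l$, and consider the map $(y',u)\mapsto y'+u$, where $y'\in\gamma$ and $u$ is a unit vector within $\delta$ of $z_i-y$. It is injective, its Jacobian is bounded away from 0, and its image lies within $2\delta$ of $z_i$. Since $z_i$ is a density point, the points of $\gamma$ with no neighbour in $A_{t_i'}$ have total length $o(\delta)$. So for small $\delta$ some point of $\gamma$ satisfies the claim for $l+1$. This proves Theorem \ref{open}.

\subsection{The colours excluded by a continuum}
Write $\|t\|$ for the distance from $t$ to $r\Z$, and call $t,t'\in\R/r\Z$ \emph{compatible} if $\|t-t'\|\ge1$. An \emph{open $r$-colouring} of an open set $\Omega$ is a locally constant function $f$ on a dense open subset of $\Omega$ that takes finitely many values in $\R/r\Z$ and gives compatible values to neighbours. The points where $f$ is defined are \emph{regular}. By a \emph{3-colouring} we mean an open 3-colouring with values in $\Z/3\Z$.

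Suppose that Theorem \ref{main} is false. Rescaling the colours, we may assume that $r$ is rational, with denominator $q$ say, and that $5\le r<6$. Rounding colours down to multiples of $1/q$ preserves compatibility. So by Theorem \ref{open} \emph{the plane has an open $r$-colouring with $5\le r<6$}. We shall derive a contradiction from this.

For any open colouring, let $S(y)$ be the set of values taken arbitrarily near $y$. Then $S(y')\subset S(y)$ for all $y'$ near $y$. If $y$ is regular and $y'$ is a neighbour of $y$, small translations of the pair show that $f(y)$ is compatible with every element of $S(y')$.

A \emph{continuum} is a compact connected set with more than one point. We use two standard facts. First, every nonempty relatively open subset of a continuum contains a continuum. Taking a point where $S$ is minimal, we see that every continuum contains one on which $S$ is constant. Second, a relatively closed subset of a connected open planar set cannot separate it unless it contains a continuum [HW, Chapter IV].

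For a continuum $K$, put
\[
\Delta(K)=\Big\{y:\ \min_{z\in K}|y-z|<1<\max_{z\in K}|y-z|\Big\}.
\]
This set is open, and its closure contains $\Gamma(z)$ for every $z\in K$. Each of its points has a neighbour in $K$. Applying this to its regular points gives the following rule.
\begin{equation}\label{excl}
\text{If $t\in S(z)$ for all $z\in K$, then all values on $\Delta(K)$ are compatible with $t$.}
\end{equation}

\section{Tripods}
In this section $f$ is either a 3-colouring or an open $r$-colouring with $r\ge4$, and it colours an open set $\Omega$ in which every point has a neighbour. Call $y$ \emph{singular} if $S(y)$ lies in no arc of length less than 2. The singular points form a relatively closed set $J$, and we call $f$ \emph{tame} if $J$ contains no continuum.

Every 3-colouring is tame. Indeed, a continuum $K\subset J$ would carry all three colours, so $\Delta(K)$ would miss $\Omega$ by \eqref{excl}, although its closure meets $\Omega$.

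\subsection{Lifting a tame colouring to the real line}
A \emph{lift} on an open subset of $\Omega$ is a locally constant real function $F$ on its regular points such that $F\equiv f\pmod r$ and $F$ has oscillation less than 2 near each non-singular point. Near a non-singular point a lift exists. It is unique up to a constant in $r\Z$, because the difference of two lifts has oscillation less than $r$ there. If $f$ is tame, the same uniqueness holds on every connected open set, since $J$ does not separate it.

\begin{lemma}\label{lift}
Let $f$ be tame. Then every point of $\Omega$ has a neighbourhood with a bounded lift. If $F,F'$ are lifts near neighbours $y_0,y_0'$, then
\[
n=\big\lfloor (F'(y')-F(y))/r\big\rfloor
\]
is the same for all regular neighbours $y,y'$ sufficiently near $y_0,y_0'$.
\end{lemma}

We call $n$ the \emph{index} of $(y_0,y_0')$. It is locally constant, and reversing the pair changes it to $-1-n$.

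\begin{proof}
Suppose first that neither point is singular. Take discs $Q\ni y_0$ and $Q'\ni y_0'$ on which $F$ and $F'$ have oscillation less than 2. For a regular $y\in Q$, and a limit value $v$ of $F'$ at a neighbour of $y$ in $Q'$, put $\alpha(y)=\lfloor(v-F(y))/r\rfloor$. Since $\|v-F(y)\|\ge1$, the bounds on oscillation show that $\alpha(y)$ does not depend on these choices, and that $\alpha(y)=\alpha(z)$ if $y$ and $z$ have a common neighbour in $Q'$. For $y$ near $y_0$, the points having such a common neighbour with $y$ include a double sector with apex $y$, of fixed size, about the direction perpendicular to $y_0'-y_0$. Two such double sectors with nearby apexes share a regular point. So $\alpha$ is constant near $y_0$.

Next let $y_0$ be arbitrary. It has an arc of neighbours in $\Omega$, and hence a non-singular one. Let $y_0'$ be any such neighbour, take $Q'$ and $F'$ as before, and take a disc $Q\ni y_0$ whose points all have neighbours in $Q'$. Let $t$ be a colour occurring in $Q$. The limit values of $F'$ at those points of $Q'$ that have a regular neighbour of colour $t$ in $Q$ are compatible with $t$ and differ by less than 2. So they lie in $[\tilde t+1,\tilde t+r-1]$ for a unique real $\tilde t\equiv t$. Define $F=\tilde t$ on the points of colour $t$ in $Q$. Then $F$ is bounded, and $n=0$ for all regular neighbours in $Q\times Q'$. By the first paragraph, $F$ differs from a lift by a constant near each non-singular point, so it is a lift. This proves the first assertion, and the second when at least one of the two points is non-singular.

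In general, take small discs $Q\ni y_0$ and $Q'\ni y_0'$ such that $\Gamma(y)\cap Q'$ is a nonempty arc for every $y\in Q$. For $y\in Q\setminus J$ the index of $(y,y')$ is defined and constant along that arc. It is therefore a locally constant function of $y$ on the connected set $Q\setminus J$, which contains all regular points of $Q$.
\end{proof}

In particular the germs of lifts form a covering space of $\Omega$.

\subsection{A tamely coloured set contains no tripod}
A \emph{tripod} consists of three paths, its \emph{legs}, with a common initial point, such that the far end, or \emph{tip}, of each leg is at distance more than 1 from every point of the other two. The legs may cross. A small uniform perturbation of a tripod that keeps the initial point is again a tripod.

\begin{lemma}\label{tripod}
If $f$ is tame, then $\Omega$ contains no tripod. In particular, no open set with a 3-colouring contains a tripod.
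\end{lemma}

\begin{proof}
Regard a tripod as a continuous map $g:Y\to\Omega$, where $Y$ is a tree with three leaves $e_1,e_2,e_3$. Choose germs of lifts continuously along $Y$. On the compact set of $(\sigma,\sigma')\in Y^2$ with $|g(\sigma)-g(\sigma')|=1$, the index plus $\frac12$ is continuous, nonzero and antisymmetric. Extend it to a continuous antisymmetric real function $h$ on $Y^2$. Then
\[
\psi(\sigma,\sigma')=|g(\sigma)-g(\sigma')|-1+ih(\sigma,\sigma')
\]
never vanishes. It equals $-1$ on the diagonal and is conjugated when its arguments are exchanged. As $Y^2$ is contractible, $\psi$ has a continuous argument $\omega$ equal to $\pi$ on the diagonal, and then $\omega(\sigma,\sigma')+\omega(\sigma',\sigma)=2\pi$.

Now move one coordinate at a time along the route
\[
(e_1,e_2)\to(e_1,e_3)\to(e_2,e_3)\to(e_2,e_1).
\]
The real part of $\psi$ stays positive. But the initial and final values of $\omega$ have sum $2\pi$, so $\omega=\pi$ somewhere on the route, a contradiction.

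For the last assertion, discard the points of the open set that have no neighbour in it. This leaves any tripod intact, because each point of a tripod has a neighbour on it.
\end{proof}

\section{Faults}
We return to our open $r$-colouring of the plane, where $5\le r<6$. A \emph{fault} is a continuum of diameter less than $\frac12$ on which $S$ is constant, together with a pair of values $t,t'\in S$ satisfying $\|t-t'\|\ge2$.

\subsection{Faults exist}
The plane contains a tripod, so the colouring is not tame. Hence there is a small continuum $K$ on which $S$ is constant and lies in no arc of length less than 2. By \eqref{excl} some colour is compatible with all of $S$, so two cyclically consecutive elements of $S$ bound a gap of length at least 2. The complementary arc contains $S$ and so also has length at least 2. Thus $K$ is a fault.

\subsection{The annulus swept out by a fault}\label{annulus}
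Let $K$ be a continuum of diameter less than $\frac12$, and take polar coordinates $(\theta,\rho)$ about a point on or very near $K$. Each ray meets each circle $\Gamma(z)$, $z\in K$, exactly once. Let $\rho_-(\theta)$ and $\rho_+(\theta)$ be the least and greatest radii of these intersections. They are continuous functions, and
\[
\Delta(K)=\{(\theta,\rho):\rho_-(\theta)<\rho<\rho_+(\theta)\}.
\]
The two functions agree only at a point $p$ with $K\subset\Gamma(p)$. There is at most one such point, and we call it the \emph{pinch} of $K$. So the \emph{midline} $\rho=(\rho_-+\rho_+)/2$ lies in $\Delta(K)$ except at the pinch. If $y\in\Delta(K)$, then $\Gamma(y)$ passes through some $z\in K$ and through $2y-z$, and each of its two arcs between these points crosses the midline. Hence every point of $\Delta(K)$ has a neighbour in $\Delta(K)$.

Now let $K$ be a fault. Rotate the circle of colours so that its pair of values is $0,s$, with $2\le s\le r/2$. By \eqref{excl}, the values on $\Delta(K)$ lie in the three intervals
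\[
A=[1,s-1],\qquad B=\Big[s+1,\frac{r+s}2\Big),\qquad C=\Big[\frac{r+s}2,r-1\Big].
\]
Since $r<6$, each has length less than 1. Labelling them $1,2,0$ respectively gives a 3-colouring of $\Delta(K)$.

Relative to $K$, a \emph{$B$-fault} is a fault whose pair is $a\in A$ and $b\in[s+1,r-2]\subset B$. A \emph{$C$-fault} is one whose pair is $a\in A$ and $c\in[s+2,r-1]\subset C$. The reflection $t\mapsto s-t$ exchanges the two notions, so we state results for one and use them for both. A $B$-fault has $2\le b-a\le r-3$, and is itself normalised by subtracting $a$. A $C$-fault is normalised by subtracting $c$. Doing so shows that
\begin{equation}\label{dual}
\text{$K'$ is a $B$-fault relative to $K$}\ \Longrightarrow\ \text{$K$ is a $C$-fault relative to $K'$,}
\end{equation}
and likewise with $B$ and $C$ exchanged.

\begin{lemma}\label{types}
Let $K'\subset\Delta(K)$ be a continuum of diameter less than $\frac12$ on which $S$ is constant and contains values $a\in A$ and $b\in B$. Then $K'$, with the pair $a,b$, is a $B$-fault. The same holds with $C$ in place of $B$.
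\end{lemma}

\begin{proof}
A point of $K'$ has a neighbour in $\Delta(K)$, so $\Delta(K')$ meets $\Delta(K)$. A value taken on the intersection is compatible with $a$ and $b$. It therefore lies in $C$ and is at least $b+1$, whence $b\le r-2$. The other case is symmetric.
\end{proof}

\subsection{A tripod assembled from three circles}
If $a,b$ is the pair of a $B$-fault, the colours compatible with both lie in
\[
[a+1,b-1]\cup[b+1,a+r-1]\ \subset\ \Sigma:=[2,r-3]\cup[s+2,s+r-2].
\]
The two arcs of $\Sigma$ have lengths $r-5<1$ and $r-4<2$. Halving the second gives a 3-colouring of the open set
\[
\Omega_B=\{y:S(y)\subset\Sigma\}.
\]
So $\Omega_B$ contains no tripod. By \eqref{excl} it contains $\Delta(K')$ for \emph{every} $B$-fault $K'$. It also contains $K$ as soon as some $B$-fault lies in $\Delta(K)$, since every value on $K$ is then compatible with the pair of that fault.

Call $u$ a \emph{$B$-point} if each of its neighbourhoods contains a $B$-fault. Every point of a $B$-fault is a $B$-point.

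\begin{lemma}\label{legs}
Let $x\in\Omega_B$, and let $u\in\Gamma(x)$ be a $B$-point. There is a point $p\in\Gamma(u)$ such that every arc of $\Gamma(u)$ that starts at $x$ and does not otherwise meet $p$ is a uniform limit of paths in $\Omega_B$ starting at $x$. If $u$ lies on a $B$-fault with a pinch, we may take $p$ to be that pinch.
\end{lemma}

\begin{proof}
Take $B$-faults shrinking to $u$, inside the given fault if there is one. Their midlines converge uniformly to $\Gamma(u)$. Passing to a subsequence, we may assume that their pinches, where they exist, converge to a point $p$. Follow the midlines, and join them to $x$ inside a small disc about $x$ contained in $\Omega_B$.
\end{proof}

\begin{lemma}\label{three}
Suppose that $\Delta(K)$ contains a $B$-fault, and let $x\in K$. Then no three $B$-points cut $\Gamma(x)$ into arcs whose lengths all lie in $(\pi/3,\pi]$.
\end{lemma}

\begin{proof}
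Suppose that $u_1,u_2,u_3$ do so, and put $x=0$. Let $\alpha$ and $\beta$ be the lengths of the clockwise and anticlockwise arcs adjacent to $u_1$. Both exceed $\pi/3$ and $\alpha+\beta\ge\pi$, so there is a $\theta\in[\pi-\beta,\alpha]\cap(\pi/3,2\pi/3)$. Rotate the plane so that $u_1=e^{i\theta}$. Then $u_2$ and $u_3$ lie in the closed lower half-plane. The point $q=2i\sin\theta$ lies on $\Gamma(u_1)$, and
\[
|q-u_j|^2\ge4\sin^2\theta+1>4\qquad(j=2,3).
\]
So $q$ is at distance more than 1 from $\Gamma(u_2)\cup\Gamma(u_3)$. Moving $q$ slightly along $\Gamma(u_1)$, we may assume that it is not the point $p$ of Lemma \ref{legs}. That lemma then applies to one of the two arcs of $\Gamma(u_1)$ from $x$ to $q$. Repeating this for $u_2$ and $u_3$ gives a tripod in $\Omega_B$, which is impossible.
\end{proof}

\section{The 3-colourings of $\Delta(K)$}
We now show that Lemma \ref{three} leaves only one kind of fault.

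\begin{proposition}\label{special}
Every fault $K$ is an arc of a unit circle $\Gamma(p)$. If $x\in K$ is not an endpoint, then $\Gamma(x)$ has an arc-length parametrisation $y(\theta)$, $0\le\theta<2\pi$, with $y(0)=p$ and the following properties.
\begin{enumerate}
\item[(i)] If $y(\theta)$ lies on a $B$-fault, then $\theta\in(2\pi/3,\pi]\cup(4\pi/3,5\pi/3)$. If it lies on a $C$-fault, then $\theta\in(\pi/3,2\pi/3)\cup[\pi,4\pi/3)$.
\item[(ii)] Each of the intervals $(2\pi/3,\pi]$ and $(4\pi/3,5\pi/3]$ contains a $\theta$ such that every neighbourhood of $y(\theta)$ contains a $B$-fault lying in $\Delta(K)$. The interval $[\pi,4\pi/3)$ contains a $\theta$ with the same property for $C$-faults.
\end{enumerate}
\end{proposition}

Throughout the proof, lifts and singular points refer to the 3-colouring of $\Delta(K)$.

\subsection{Choice of a circle}
We need $x\in K$ such that $\Gamma(x)\setminus\Delta(K)$ is contained in a pair of antipodal points. If $y\in\Gamma(x)\setminus\Delta(K)$, then $K$ lies weakly on one side of $\Gamma(y)$. So for one of the vectors $e=\pm(y-x)$ we have $(z-x)\cdot e\le|z-x|^2/2$ for all $z\in K$. If this holds for two independent vectors $e$, then some linear functional with rational coefficients has a strict local maximum on $K$ at $x$. Only countably many points are of this kind, so a suitable $x$ exists. If $K$ is an arc of $\Gamma(p)$, every $x$ other than an endpoint is suitable, the pair being $p$ and $2x-p$.

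Fix a suitable $x$. Take polar coordinates about it, with the axis through the antipodal pair and with $\theta=0$ at the pinch if there is one. Let $y(\theta)$ be the point $(\theta,1)$, so that $y(\theta)\in\Delta(K)$ for $\theta\notin\pi\Z$. Unroll the annulus to
\[
\widetilde\Delta=\{(\theta,\rho)\in\R^2:\rho_-(\theta)<\rho<\rho_+(\theta)\}.
\]
Let $N(\theta_0)$ be the intersection of $\widetilde\Delta$ with a small open square centred at $(\theta_0,1)$. Since $\rho_-\le1\le\rho_+$, this set is connected unless $y(\theta_0)$ is the pinch. In that case it has one component on each side of $\theta_0$.

\subsection{Two constraints on the lift}
The components of $\widetilde\Delta$ are simply connected, so each carries a lift $F$, with integer values. When neither $\theta$ nor $\theta+\pi/3$ is in $\pi\Z$, let $n(\theta)$ be the index of the pair $(\theta,1),(\theta+\pi/3,1)$. This function is locally constant.

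Let $\theta_0\in\pi\Z$ and fix a sign. Each point of $N(\theta_0)$ has an arc of neighbours in a small disc about $(\theta_0\pm\pi/3,1)$, which is an interior point of $\widetilde\Delta$. The index of these pairs is therefore constant over each component of $N(\theta_0)$. It follows that $n(\theta)$ can change only when $\theta$ or $\theta+\pi/3$ passes the pinch.

If there is no pinch, then $n$ is a constant $k$, and
\begin{equation}\label{period}
F(\theta+2\pi,\rho)=F(\theta,\rho)+T
\end{equation}
for some $T\in3\Z$. If there is a pinch, let $k$ be the value of $n$ on $(0,5\pi/3)$. Keep $F$ on $0<\theta<2\pi$ and define it elsewhere by \eqref{period}, choosing $T\in3\Z$ so that $n=k$ on $(5\pi/3,2\pi)$ as well. In both cases $n=k$ throughout. Reversing the direction of $\theta$ replaces $k$ by $-1-k$, so we may assume that $k\ge0$.

For $\theta\notin\pi\Z$, let $V(\theta)$ be the finite set of limit values of $F$ at $(\theta,1)$. We have the following two constraints.
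\begin{enumerate}
\item[(R1)] Let $\theta,\theta+\pi/3\notin\pi\Z$. Each element of $V(\theta)$ or of $V(\theta+\pi/3)$ belongs to a pair $(m,m')\in V(\theta)\times V(\theta+\pi/3)$ with $m'-m\in\{3k+1,3k+2\}$.
\item[(R2)] Let $\theta\notin\pi\Z$, and let $\theta_1,\theta_2\notin\pi\Z$ be sufficiently near $\theta-\pi/3$ and $\theta+\pi/3$ respectively. Then $6k+2\le m_2-m_1\le6k+4$ for \emph{all} $m_1\in V(\theta_1)$ and $m_2\in V(\theta_2)$.
\end{enumerate}
For (R1), translate the pair slightly so that both points are regular and the relevant one has the given value. For (R2), take regular points near $(\theta_1,1)$ and $(\theta_2,1)$ with values $m_1$ and $m_2$. Their unit circles cross at a point of $\widetilde\Delta$ near $(\theta,1)$. A small translation makes all three points regular, and both consecutive pairs have index $k$.

\subsection{The period}
Call $\theta$ \emph{generic} if it is not a multiple of $\pi/3$, and for generic $\theta$ put $M(\theta)=\max V(\theta)$. By (R1),
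\begin{equation}\label{step}
M(\theta+\pi/3)-M(\theta)\in\{3k+1,3k+2\}.
\end{equation}
This shows that $M$ is bounded on bounded sets, even near $\pi\Z$. Summing six steps gives $T\in\{18k+6,18k+9,18k+12\}$.

Suppose that $T$ is one of the two extreme values. Then the difference in \eqref{step} is a constant $d$, and $2d$ is an endpoint of $[6k+2,6k+4]$. If $\theta_0+\pi/3\notin\pi\Z$, then (R2) gives
\[
M(\theta_2)+2d-M(\theta_1)\in[6k+2,6k+4]
\]
for all generic $\theta_1,\theta_2$ near $\theta_0$. Exchanging $\theta_1$ and $\theta_2$, we see that $M$ is constant near $\theta_0$. A shift by $\pi/3$ gives the same conclusion for the remaining $\theta_0$. So $M$ is constant, contrary to $T>0$. Hence $T=3L$, where $L=6k+3$.

\subsection{The first passage through each level}
For $j\in\Z$, let $\tau_j$ be the infimum of the generic $\theta$ with $M(\theta)\ge j$. This is finite and nondecreasing in $j$, and $\tau_{j+3L}=\tau_j+2\pi$. We claim that
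\begin{equation}\label{gaps}
\pi/3<\tau_{j+L}-\tau_j\le\pi.
\end{equation}
By \eqref{step}, $\tau_{j+3k+1}\le\tau_j+\pi/3\le\tau_{j+3k+2}$. Since $3k+2\le L\le3(3k+1)$, this gives \eqref{gaps} except for strictness.

Suppose that $\tau_{j+L}=\tau_j+\pi/3$. Take generic $\theta'$ near $\tau_j$ and $\theta''$ near $\tau_{j+L}$ with $M(\theta')\le j-1$ and $M(\theta'')\ge j+L$. By \eqref{step}, both
\[
M(\theta''+\pi/3)-M(\theta')\quad\text{and}\quad M(\theta'')-M(\theta'-\pi/3)
\]
are at least $9k+5$. At least one of $\tau_{j+L}$ and $\tau_j$ is not in $\pi\Z$, and (R2) at that angle bounds one of these differences by $6k+4$. This proves \eqref{gaps}.

Next suppose that $y(\tau_j)$ is not the pinch. Then $N(\tau_j)$ is connected, and $F$ takes both values less than $j$ and values at least $j$ on it. The points where $F$ has limit values of both kinds form a relatively closed set that separates $N(\tau_j)$. That set therefore contains a continuum on which $S$ is constant. By tameness this continuum is non-singular, so the limit values of $F$ on it are $j-1$ and $j$. By Lemma \ref{types}:
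\begin{enumerate}
\item[(R3)] If $y(\tau_j)$ is not the pinch, each of its neighbourhoods contains a fault lying in $\Delta(K)$, which is a $B$-fault if $j\equiv2$ and a $C$-fault if $j\equiv1\pmod3$.
\end{enumerate}
Now let $j\not\equiv0\pmod3$. By \eqref{gaps}, (R3) and Lemma \ref{three}, one of $y(\tau_j)$, $y(\tau_{j+L})$, $y(\tau_{j+2L})$ must be the pinch, and the pinch is not a point of the corresponding type. In particular $K$ has a pinch $p$, so it is an arc of $\Gamma(p)$, and $p$ lies on no $B$-fault or $C$-fault.

\subsection{The colouring of a pinched annulus}
We have just seen that each of the $2L/3$ residue classes modulo $L$ that are not divisible by 3 contains a $j$ with $\tau_j=0$. On the other hand, (R2) at the angle $\pi/3$ shows that the elements of the sets $V(\theta)$, for $\theta$ near 0, differ by at most 2. So the integers $j$ with $\tau_j=0$ form an interval with at most two elements. Hence $L=3$, $k=0$ and $T=9$. After adding a multiple of 3 to $F$, we have $\tau_1=\tau_2=0$. Thus $V(\theta)\subset(-\infty,0]$ for generic $\theta<0$, while values at least 2 occur for $\theta$ arbitrarily near 0.

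The substitution $(\theta,F)\mapsto(-\theta,2-F)$ preserves (R1) and (R2) and exchanges the labels of $B$ and $C$. So the same argument gives an integer $c$ such that $V(\theta)\subset[c+2,\infty)$ for generic $\theta>0$, while values at most $c$ occur for $\theta$ arbitrarily near 0. Since the values near 0 differ by at most 2, we have $c=0$.

By (R1) it follows that $V=\{0\}$ on $(-\pi/3,0)$ and $V=\{2\}$ on $(0,\pi/3)$. Using (R1) forwards from the latter interval, and backwards from $(5\pi/3,2\pi)$, where $V=\{9\}$, we obtain this table.
\[
\begin{array}{c|cccccc}
3\theta/\pi\in&(0,1)&(1,2)&(2,3)&(3,4)&(4,5)&(5,6)\\ \hline
V(\theta)\subset&\{2\}&\{3,4\}&\{4,5,6\}&\{5,6,7\}&\{7,8\}&\{9\}
\end{array}
\]
Apply (R2) at $\pi/3$, with $\theta_1$ on either side of 0. It gives $V(2\pi/3)\subset[2,4]\cap[4,6]$, so $V(2\pi/3)=\{4\}$. In the same way, (R2) at $5\pi/3$ gives $V(4\pi/3)=\{7\}$. Taking limits in the table, $V(\pi/3)$ contains 2 and one of $3,4$, and $V(5\pi/3)$ contains 9 and one of $7,8$.

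Suppose that $\theta\ne0,\pi$ and that $y(\theta)$ lies on a fault. Since $S$ is constant on that fault, tameness shows that $y(\theta)$ is non-singular. So $V(\theta)$ has the form $\{3i+1,3i+2\}$ for a $B$-fault and $\{3i,3i+1\}$ for a $C$-fault. The values just listed now give (i). They also give
\[
\tau_5\in(2\pi/3,\pi],\qquad\tau_7\in[\pi,4\pi/3),\qquad\tau_8\in(4\pi/3,5\pi/3],
\]
and (ii) follows from (R3). This proves Proposition \ref{special}.

\section{A tripod assembled from two circles}

\subsection{Choice of the circles}
Take any fault $K_0$, with pinch $p_0$. By Proposition \ref{special}(ii), there is a fault $K\subset\Delta(K_0)$ that is a $C$-fault relative to $K_0$ and whose points are all at distance more than $\sqrt3$ from $p_0$. From now on, $B$-faults and $\Omega_B$ are taken relative to $K$. By \eqref{dual}, $K_0$ is a $B$-fault.

Let $x\in K$ not be an endpoint. Since $x\in\Delta(K_0)$, the circle $\Gamma(x)$ crosses the arc $K_0$ transversally at some point $u$. By Proposition \ref{special}(i), $u$ lies in one of the two intervals allowed for $B$-faults. By (ii), applied to the other interval, there is a point $v\in\Gamma(x)$ with $|u-v|>1$, each of whose neighbourhoods contains a $B$-fault lying in $\Delta(K)$. In particular $K\subset\Omega_B$.

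Choose such a fault $K_1$ very near $v$, let $p_1$ be its pinch, and let $v'\in K_1$ not be an endpoint. Then $v'$ has a neighbour $x'\in K$ near $x$. Indeed, either $\Gamma(v)$ crosses $K$ transversally at $x$, or $x$ is the only point where it meets $K$, in which case any neighbour of $v'$ in $K$ will do. In turn $x'$ has a neighbour $u'\in K_0$ near $u$. Replace $u,x,v$ by $u',x',v'$. By \eqref{dual}, $K$ is a $C$-fault relative to $K_1$, so Proposition \ref{special}(i), applied to $K_1$ and $v$, gives $|x-p_1|>1$. Altogether we have $x\in\Omega_B$, $u\in K_0\cap\Gamma(x)$ and $v\in K_1\cap\Gamma(x)$, with
\[
|u-v|>1,\qquad|x-p_0|>\sqrt3,\qquad|x-p_1|>1.
\]
So Lemma \ref{legs} applies to both arcs of $\Gamma(u)$ of length $2\pi/3$ starting at $x$. For small $\varepsilon>0$, it also applies to both arcs of $\Gamma(v)$ of length $\pi/3+2\varepsilon$ starting at $x$.

\subsection{Choice of the legs}
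Choose coordinates so that $x=0$, $u=1$ and $v=e^{i\varphi}$, with $\pi/3<\varphi\le\pi$. Let $\lambda_\pm$ be the two arcs of $\Gamma(u)$ just described. Their tips are $q_\pm=\sqrt3\,e^{\pm i\pi/6}$, and
\[
|q_\pm-v|^2=4-2\sqrt3\cos(\varphi\mp\pi/6).
\]
Hence $q_-$ is at distance more than 1 from $\Gamma(v)$, and so is $q_+$ if $\varphi>2\pi/3$.

Suppose that $\varphi>2\pi/3$. Each of $q_\pm$ is at distance at least $\sqrt3$ from the arc $\lambda_\mp$. Since $|u-v|>1$, we can choose a point of $\Gamma(v)$ other than $p_1$ at distance more than 2 from $u$. Join $x$ to it by an arc of $\Gamma(v)$ that avoids $p_1$. This arc and $\lambda_\pm$ form a tripod.

Suppose instead that $\varphi\le2\pi/3$. Take $\lambda_-$ and the two arcs of $\Gamma(v)$ of length $\pi/3+2\varepsilon$. The tips of the latter are
\[
w_\pm=\ell\,e^{i(\varphi\pm(\pi/3-\varepsilon))},\qquad\text{where }\ell=2\sin(\pi/6+\varepsilon)>1,
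\]
and each is at distance more than 1 from the other arc of $\Gamma(v)$. The points of $\lambda_-$ are $z=2\sin\beta\,e^{i(\beta-\pi/2)}$ for $0\le\beta\le\pi/3$. Writing $\psi_\pm=\varphi\pm(\pi/3-\varepsilon)-\beta+\pi/2$, we have
\[
|w_\pm-z|^2=\ell^2+4\sin\beta\,(\sin\beta-\ell\cos\psi_\pm).
\]
For small $\varepsilon$ we have $\pi/2<\psi_+<3\pi/2$, so $\cos\psi_+<0$. When $\varepsilon=0$ we have
\[
\ell\cos\psi_-=\sin\big(\beta-(\varphi-\pi/3)\big)<\sin\beta\qquad(0\le\beta\le\pi/3),
\]
and by compactness $\ell\cos\psi_-<\sin\beta$ remains true for small $\varepsilon$. Thus $|w_\pm-z|\ge\ell>1$, and the three arcs form a tripod.

In either case Lemma \ref{legs} gives a tripod in the 3-coloured set $\Omega_B$, contrary to Lemma \ref{tripod}. This completes the proof of Theorem \ref{main}.

\section{Status of the case $r=6$}
We have not decided whether $\chi$ is 6 or 7. The hypothesis $r<6$ is what makes $\Delta(K)$ and $\Omega_B$ 3-colourable. When $r=6$, a boundary between the colours 0 and 2 leaves the four mutually compatible colours $1,3,4,5$ available on its annulus, and Lemma \ref{tripod} no longer applies.

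If $\chi=6$, as Davies [Dav] has conjectured, then Theorem \ref{main} is sharp and $\chi_c=6$. Otherwise $\chi_c$ lies in $(6,\,4+4/\sqrt3\,]$. By Theorem \ref{open}, the first alternative holds exactly when there are six open sets, none containing two points at distance 1, whose union is dense in the plane.

\end{document}
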